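\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prp}{Proposition}[section]
\newtheorem{lm}[prp]{Lemma}
\newtheorem{cor}[prp]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[prp]{Definition}
\newtheorem{rem}[prp]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ann}{\mathbb A}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Bc}{\mathcal B}
\newcommand{\m}{\mathfrak m}
\newcommand{\gp}{\mathfrak p}
\newcommand{\gq}{\mathfrak q}
\newcommand{\p}{\partial}
\newcommand{\SK}{\mathsf S}
\newcommand{\Dw}{\mathsf E}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{Semicontinuity of the spectrum of quantum connections}
\author{Claude}
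\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The spectral dimension of the quantum connection is proved to be upper
semicontinuous for every smooth complex projective variety $X$. More precisely,
when an eigenvalue of the Euler multiplication splits, the spectrum of the
original block majorizes the union of the spectra of the new blocks. In
particular, the spectral dimension is at most $\dim X$ at every point of the base
of big quantum cohomology, however special.

For all large primes $p$ we construct a Frobenius intertwiner of the quantum
connection from quantum $K$-theory, and continue it to the irregular singular
point. Its orders of vanishing there are, up to sign and a bounded error, $p$
times the spectral numbers. The theorem follows from the semicontinuity of an
order of vanishing.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper studies how the asymptotics of the solutions of the quantum
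differential equation change when the quantum parameters are specialized.

Let $X$ be a smooth connected complex projective variety of dimension $n$. Its
genus zero Gromov--Witten invariants define a family of connections
\begin{equation}\label{eq:nabla}
\nabla_x=z\p_z+\mu-z^{-1}E(x)
\end{equation}
on $H^*(X)$. Here $x$ is a point of the base of big quantum cohomology, $E(x)$ is
quantum multiplication by the Euler field, and $\mu$ acts on $H^k(X)$ by
$(k-n)/2$. An eigenvalue $u$ of $E(x)$ of multiplicity $m$ determines a block of
$\nabla_x$ of rank $m$ at $z=0$. The powers of $z$ in the formal solutions
$e^{-u/z}(z^\alpha y_0+\cdots)$ of this block and of its exterior powers give
numbers $\alpha_1\le\dots\le\alpha_m$, called the spectrum of the block. The
number $\delta=-2\alpha_1$ is its spectral dimension.

If the block is the Brieskorn lattice of an isolated critical point, these are the
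centered spectral numbers of the singularity. Varchenko \cite{V} and Steenbrink
\cite{St} proved that those are semicontinuous. In particular $\delta$ cannot
increase when a critical point is deformed. Their proofs use Hodge theory, which
is not available for the quantum connection of a general variety.

Katzarkov, Kontsevich and Pantev \cite{KKP} conjectured that quantum connections
nevertheless have the properties of connections coming from Hodge theory. For the
small quantum connection of a Fano manifold, Pomerleano and Seidel \cite{PS} (under
a hypothesis on the anticanonical divisor) and Chen \cite{Ch} proved that the blocks
are regular singular after removal of $e^{-u/z}$ and have rational exponents. This
concerns the exponents modulo $\Z$. The numbers themselves matter in the theory
of atoms \cite{KKPY}, where blocks serve as obstructions to rationality.
Cavenaghi, Katzarkov and Kontsevich list the bound $\delta\le\dim X$ for generic
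blocks among the open problems of that theory \cite[Chapter 1]{CKK}. They put
forward the semicontinuity of $\delta$ for singularities as the model for the
conjectural behaviour of the spectral dimension \cite[\S9.5.3, Conjecture 9.18]{CKK}.

We prove this semicontinuity for every $X$ and every specialization of the
parameters. Suppose that several blocks merge into one block with spectrum
$\alpha_1\le\dots\le\alpha_m$, and let $\beta_1\le\dots\le\beta_m$ be the union of
their spectra. Theorem \ref{th:main} states that
\begin{equation}\label{eq:main}
\beta_1+\dots+\beta_k\ \ge\ \alpha_1+\dots+\alpha_k,\qquad k=1,\dots,m.
\end{equation}
The case $k=1$ is the semicontinuity of $\delta$. Specializing to the large radius
limit gives $\delta\le n$ at all points. We assume neither convergence, nor
positivity of $c_1(X)$, nor the existence of a mirror. We do not prove the
analogue of the finer statement of \cite{V,St}, which counts spectral numbers in
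unit intervals.

Section \ref{s:basics} recalls the facts on formal and $p$-adic connections that
we use, and section \ref{s:qc} fixes the notation for quantum cohomology.

In section \ref{s:frob} we construct an intertwiner between the quantum connection
and its pull-back under $z\mapsto p!\,z^p$, and bound its denominators. Frobenius
structures on quantum connections were proposed by Kontsevich, Schwarz and
Vologodsky \cite{KSV} for Calabi--Yau threefolds, where one is constructed in
\cite{BLP}. In the Fano case an overconvergent one was conjectured by Bai,
Pomerleano and Seidel \cite{BPS}. Smirnov \cite{Sm} obtained such structures in
examples as limits of intertwiners of $q$-difference equations. Our construction
also passes through $K$-theory. Its geometric input is the adelic
characterization of Givental and Tonita \cite{GT}, in the permutation-equivariant
form of \cite{GX}.

A special point of the base is defined by formal power series with unknown
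denominators. In section \ref{s:test} we replace a given specialization by a
two-parameter family with the same spectra which converges $p$-adically. In
section \ref{s:cont} we continue the intertwiner to $z=0$ along this family. This
also shows that the spectrum is defined at every point. The inequalities
(\ref{eq:main}) are proved in section \ref{s:semi}.

The valuation $v$ is normalized by $v(p)=1$, and the valuation of a matrix is the
minimum over its entries. We write $v_\varrho$ for the Gauss valuation on the circle
$v(z)=\varrho$. The letter $C$ denotes constants which do not depend on $p$.

\section{Basics of formal and $p$-adic connections}\label{s:basics}

\subsection{Normal form and spectrum}

Let $k$ be a field of characteristic zero, and let $\nabla=z\p_z+A(z)$, where $zA$
is an $N\times N$ matrix over $k[[z]]$. By the Hukuhara--Turrittin--Levelt
theorem, after a finite extension of $k$ there is a matrix $g$ over some
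$k[[z^{1/b}]]$, with $\det g\ne0$, such that
\begin{equation}\label{eq:nf}
\nabla\circ g=g\circ(z\p_z-\Lambda-\Theta).
\end{equation}
Here $\Lambda$ is diagonal. Its entries $\Lambda_j=u_j/z+\cdots$ are polynomials in
$z^{-1/b}$ without constant term, and the $u_j$ are the eigenvalues of
$-zA|_{z=0}$. The matrix $\Theta$ is a constant Jordan matrix which commutes with
$\Lambda$. Its diagonal entries $\nu_j$ are the exponents. The connection has
\emph{exponential type} if $\Lambda_j=u_j/z$ for all $j$. In this case we take $b=1$.

For a set $J$ of indices, let $g_J$ be the exterior product of the corresponding
columns of $g$, and put $\nu_J=\sum_{j\in J}\nu_j$. The \emph{shape} of $\Lambda$ is
the list of the coefficients of the $\Lambda_j$ and $\Lambda_i-\Lambda_j$ that
vanish. By the \emph{formal type} we mean $b$, $\Theta$, the shape of $\Lambda$ and
the orders $\ord_z g_J$. We use two standard facts.

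\begin{description}
\item[(F1)] If (\ref{eq:nf}) holds modulo $z^\ell$ with $\ell$ large, then it holds
exactly after a change of $g$ by $O(z^{\ell-\ell_0})$. The constant $\ell_0$, and
the size required of $\ell$, depend only on $b$, $\Theta$ and a bound for
$\ord\det g$.
\item[(F2)] Let $\Pi_u$ be the projector onto the span of the columns of $g$ with
$u_j=u$, along the other columns. Then $\Pi_u$ has entries in $k[[z]]$, and
$\Pi_u(0)$ is the spectral projector of $-zA|_{z=0}$.
\end{description}

\begin{df}
Let $\nabla$ have exponential type and rational exponents. The \emph{spectrum}
$\alpha_1\le\dots\le\alpha_m$ of the block $u$ is defined by
\begin{equation}\label{eq:spec}
\alpha_1+\dots+\alpha_k=\min_J\,(\ord g_J+\nu_J),
\end{equation}
where $J$ runs over the $k$-element subsets of $\{j: u_j=u\}$. The \emph{spectral
dimension} of the block is $-2\alpha_1$.
\end{df}

Thus the $\alpha_i$ are the orders of the elementary divisors of the matrix with
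columns $z^{\nu_j}g_j$, $u_j=u$. They do not depend on the normal form, and
$\alpha_1$ is the least power of $z$ in a formal solution of the block. By (F2),
if $J$ runs over the $k$-element subsets of a union of blocks, the minimum in
(\ref{eq:spec}) is the sum of the $k$ smallest elements of the union of their spectra.

\subsection{Radii of convergence}

Now let $k$ be a complete valued extension of $\Q_p$. For a connection on an open
annulus, let $f_1(\varrho)\ge\dots\ge f_N(\varrho)\ge0$ be the numbers $-\log_p$ of
its intrinsic subsidiary radii on the circle $v(z)=\varrho$. They are unchanged by
coverings $z^{1/b}$ with $p\nmid b$. The following results are due mainly to
Dwork, Robba, Christol, Mebkhout and Kedlaya. We quote them from \cite{Ke}.

\begin{description}
\item[(P1)] The connection $z\p_z-\nu$ with $\nu\in\Z_p$ has $f=0$. The rank one
connection $z\p_z-a(z)$ with $v_\varrho(a)<0$ has $f=\frac1{p-1}-v_\varrho(a)$
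\cite[Chapters 6, 9]{Ke}.
\item[(P2)] If all $f_i<\frac p{p-1}$, then pull-back by $z\mapsto z^p$ divides all
$f_i$ by $p$ \cite[\S10.4]{Ke}.
\item[(P3)] Each function $f_1+\dots+f_i$ is convex \cite[Theorem 11.3.2]{Ke}. If it
is affine and $f_i>f_{i+1}$ throughout, there is a unique direct sum decomposition
which separates the first $i$ radii from the others \cite[\S12.4]{Ke}.
\item[(P4)] Suppose that all $f_i$ vanish identically, and that on some subannulus
the connection is isomorphic to $z\p_z-\Theta$, where $\Theta$ is constant and its
eigenvalues are algebraic numbers in $\Z_p$. Then it is isomorphic to
$z\p_z-\Theta$ on the whole annulus \cite[Theorem 13.6.1]{Ke}.
\item[(P5)] If $A$ converges near $z=0$ and the exponents are algebraic, then $g$
in (\ref{eq:nf}) converges near $z=0$ (Clark \cite{Cl}, Baldassarri \cite{Bal}).
\end{description}

Comparison of Laurent coefficients shows that a horizontal map from
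$z\p_z-\Theta'$ to $z\p_z-\Theta$, on any annulus, has entries
\begin{equation}\label{eq:mono}
\mathrm{const}\cdot z^{\nu_i-\nu'_j},
\end{equation}
which vanish unless $\nu_i-\nu_j'\in\Z$. In particular the isomorphism given on the
subannulus in (P4) extends to the whole annulus.

\section{The quantum connection}\label{s:qc}

Put $H=H^*(X,\Q)$ and $c_1=c_1(X)$. Choose nef classes $D_1,\dots,D_r$ which
generate the N\'eron--Severi group modulo torsion and have ample sum. Write
$Q^\beta=\prod Q_i^{D_i\cdot\beta}$. Let $t=\sum t^a\phi_a$, where $\phi_a$ is a
homogeneous basis of $H^{\rm ev}$. Put $x=(Q,t)$ and $\Oc=\Q[[x]]$, and let $\m$ be
the ideal generated by the $x_i$. The \emph{degree} of a monomial is its usual
degree in $x$. The operator $E(x)$ in (\ref{eq:nabla}) is quantum multiplication by
$c_1+\sum(1-\frac12\deg\phi_a)t^a\phi_a$. It acts on all of $H$, including the odd
part.

We also use \emph{weights}. A class in $H^{2d}$, and an operator raising
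cohomological degree by $2d$, have weight $d$. We put $\wt z=1$ and
$\wt t^a=1-\frac12\deg\phi_a$, and choose integers $\wt Q_i$ with
$\wt Q^\beta=c_1\cdot\beta$. The operator
$$
S(x,z)\phi=\phi+\sum_{\beta,k,b}\frac{Q^\beta}{k!}
\Bigl\langle\phi,t,\dots,t,\frac{\phi_b}{z-\psi}\Bigr\rangle_{0,k+2,\beta}\phi^b ,
$$
where $\phi_b,\phi^b$ now run over dual bases of $H$, is homogeneous of weight zero.
It satisfies $S(1)=1+t/z+\cdots$ and
\begin{gather}
z\p_{t^a}S=S\circ(\phi_a\star),\qquad
S(Q,t+D,z)=e^{D/z}S(Qe^{D},t,z)\quad(D\in H^2),\label{eq:div}\\
S\circ\nabla_x=\nabla_0\circ S,\qquad \nabla_0=z\p_z+\mu-c_1/z.\label{eq:S}
\end{gather}
The operators $\p_{t^a}+z^{-1}\phi_a\star$ and $Q_i\p_{Q_i}+z^{-1}D_i\star$ extend
$\nabla_x$ to a flat connection.

A \emph{point} is a prime ideal $\gp\subset\Oc$. We consider $\nabla$ at $\gp$ over an
algebraic closure of the fraction field of $\Oc/\gp$. Let $\gp\subset\gq$. Adjoin to
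$\Oc/\gp$ the eigenvalues of $E$, which are integral over it, and choose a prime
over $\gq$ in the resulting ring. This assigns an eigenvalue at $\gq$ to each
eigenvalue at $\gp$. We call this choice a \emph{specialization}.

\begin{lm}\label{lm:const}
The exponents at any point $\gp$ are algebraic numbers. The formal type is constant
on a dense open subset of $\Spec\Oc/\gp$.
\end{lm}
\begin{proof}
By flatness the formal monodromy is constant, so the exponents are killed by all
continuous derivations of $\Oc/\gp$ with values in its fraction field. This ring is
finite over a power series ring over $\Q$, so the exponents are algebraic. For the
second statement, apply (F1) after inverting finitely many elements in a finite
extension of $\Oc/\gp$.
\end{proof}

\section{The Frobenius intertwiner}\label{s:frob}

\subsection{Statement}

We consider families, indexed by primes $p$, of power series over $\Q_p$. Their
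coefficients may be matrices of Laurent polynomials in auxiliary variables.

\begin{df}
A family is \emph{bounded of level $i$} if, for some $C$ and all large $p$, the
coefficients of the monomials of degree $e$ have valuation at least $-Ce/p^i$.
\end{df}

The valuations are integers, so $e$ may be replaced here by $e+1$. Rescaling the
variables shows that boundedness of level $i$ is preserved by ring operations,
differentiation, substitution and division by a fixed monomial. It is also preserved
by taking inverses and implicit functions, provided that the constant or linear term
in question is invertible over $\Z_p$.

Put $x^p=(x_i^p)$ and
$$
w=p!\,z^p,\qquad \nabla^\varphi_x=z\p_z+p\bigl(\mu-w^{-1}E(x)\bigr).
$$
Thus $\nabla^\varphi_x$ is the pull-back of $\nabla_x$ by $z\mapsto w$.

\begin{thm}\label{th:frob}
The structure constants of the quantum product are bounded of level $1$. Moreover,
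let an integer $K\ge2$ be given. For all large $p$ there are a series
$\tau\in H^{\rm ev}\otimes\Q_p[[x]]$ of weight one and invertible operators of
weight zero
$$
R\in\End H\otimes\Q_p[z][[x]],\qquad W\in\End H\otimes\Q_p[z^{\pm1}][[x]]
$$
with the following properties.
\begin{enumerate}
\item $\tau\equiv t$ and $R\equiv1$ modulo $\m^K$, and $\tau$ is bounded of level $1$.
\item Write $\nabla^B_x=R\circ\nabla_{(Q,\tau(x))}\circ R^{-1}=z\p_z+\mu-z^{-1}B(x,z)$.
Then $B$, $W$ and $W^{-1}$ are bounded of level $2$.
\item The operator $W^{-1}(w/pz)^\mu$ is horizontal from
$\nabla^\varphi_{(Q^p,\tau(x^p))}$ to $\nabla^B_x$.
\end{enumerate}
\end{thm}

Note that $w/pz=(p-1)!\,z^{p-1}$. We adjoin a square root of $(p-1)!$ when it is
needed. The rest of this section proves the theorem.

\subsection{Quantum $K$-theory}

From now until the end of the section $z=1-q$.

\subsubsection*{Birkhoff factors}
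Let $A\in\End H\otimes\Q_p((z))[[x]]$, and suppose that $A_0=A\bmod\m$ is
multiplication by a unipotent cohomology class. Then $A=A_-A_+$ uniquely, where
$A_-=1+O(1/z)$ and $A_+$ is regular and invertible at $z=0$. Indeed, $A_0$ is
factorized by splitting its logarithm. Write $A=(A_0)_-(1+V)(A_0)_+$. The
factors of $1+V$ are then found recursively, as sums of products of copies of $V$
with projections onto polar or regular parts inserted.

Two properties follow. First, if all terms of $A$ have weight $\ge0$, the same holds
for $A_\pm$, and taking the part of weight zero commutes with factorization.
Second, suppose that the coefficients of $A$ are analytic on a disc
$v(z)\ge\varrho$ apart from a pole at $0$. Then the projections do not decrease
$v_\varrho$.

\subsubsection*{The adelic characterization}
Let the Adams operations act on $\Q_p[[x]]$ by $x\mapsto x^m$. For
$T\in K^0(X)\otimes\m$ consider the following operator of permutation-equivariant
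quantum $K$-theory:
$$
\SK(q)\gamma=\gamma+\sum_{\beta,k,b}Q^\beta\gamma_b
\Bigl\langle\frac{\gamma^b}{1-qL},\gamma,T,\dots,T\Bigr\rangle^{S_k}_{0,k+2,\beta}.
$$
Here $\gamma_b,\gamma^b$ are dual bases of $K^0(X)$. The bracket is the Euler
characteristic of the $S_k$-invariant part of the cohomology, taken with the virtual
structure sheaf. In the notation of \cite{GX}, $\SK$ is the derivative of
$\mathbf f_1$ in $\mathbf t_1$ at the point where all $\mathbf t_r$ equal $T$. Its
coefficients are rational in $q$, with poles only at roots of unity. We identify
$K$-theory with cohomology by $\ch$. For large $p$ this identifies the
$\Z_p$-lattices.

To make $\SK$ act on odd classes as well, apply the statements below to the product
of $X$ with an elliptic curve, with $T$ pulled back from $X$. All operators then have
the form $A\otimes1$, where $A$ acts on the whole of $H$.

We use \cite[Theorem 1]{GX}, together with the description of the fake
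$K$-theoretic cone and its tangent spaces \cite{CG,GF,GT}. They give the following
two statements.

\begin{description}
\item[(K1)] The expansion at $q=1$ has the form
$\SK=\Delta\,S(Q,\tau_T,-\log q)\,A_1$, where $A_1$ is regular and invertible. Here
$\tau_T\in H^{\rm ev}\otimes\Q_p[[x]]$ has constant term in $H^{\ge4}$. The operator
$\Delta$ is multiplication by a characteristic class depending on $z$ but not on $x$,
and $\Delta-1$ has only terms of positive weight.
\end{description}
Let $\Sigma(x,z)=\SK_-$ be the Birkhoff factor of this expansion.
\begin{description}
\item[(K2)] At a root of unity $\zeta$ of order $m>1$,
$$
\SK=\Delta_\zeta\; m^\mu\,\Sigma(x^m,1-q^{m^2})\,m^{-\mu}\,A_\zeta ,
$$
where $A_\zeta$ and $\Delta_\zeta$ are regular and invertible at $\zeta$. In terms of
the Chern roots $\xi_i$ of $T_X$ one has $\Delta_\zeta=\prod d(\xi_i)/d(0)$, where
$d$ is the expansion at $q=\zeta$ of
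$$
d(\xi)=\exp\sum_{k>0}\Bigl(\frac{e^{-k\xi}}{k(1-q^k)}
-\frac{e^{-km\xi}}{k(1-q^{km^2})}\Bigr).
$$
\end{description}
Indeed, differentiating the conditions of that theorem in $\mathbf t_1$ shows that the
columns of $\SK$ lie in the modules spanned by the displayed factors. They are bases
of these modules because they are bases modulo $\m$.\footnote{If the infinite
products represented by $d$ are started one factor later, $\Delta_\zeta$ changes by
a class independent of $q$. For $m=p$ large, that class is $p$-integral and equals
$1$ plus terms of positive weight. The proof is the same in either normalization.}

By homogeneity of $S$, the terms of degree $e$ in $\Sigma$ have a pole of order at
most $Ce$. Adding to $T$ a term $T'$ of degree $e$ changes $\SK$ by $T'/z$, and hence
$\tau_T$ by $\ch T'$, modulo $\m^{e+1}$.

Write $T=\sum a_im_i\gamma_{b_i}$ with $a_i\in\Q_p$ and monomials $m_i$.

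\begin{lm}\label{lm:F}
There is an expansion
\begin{equation}\label{eq:exp}
\SK=\sum_{j\le k,\ \beta}\ \prod_i\binom{a_i}{j_i}m_i^{k_i}\cdot Q^\beta F_{jk\beta}(q),
\end{equation}
in which the $F_{jk\beta}$ do not depend on the $a_i$. Call $l=|k|+\deg Q^\beta$ the
\emph{length} of a term. Then
$$
v_{2/p}(F_{jk\beta})\ge-Cl/p,\qquad v_{4/p^2}(F_{jk\beta})\ge-Cl/p^2 .
$$
\end{lm}
\begin{proof}
Regard the $m_i$ as independent variables of degree one. The coefficient of
$m^kQ^\beta$ is a polynomial of degree at most $k_i$ in $a_i$. For integers $a_i$ its
Taylor coefficients at $q=0$ are Euler characteristics. Hence $F=F_{jk\beta}$ is a
$p$-integral polynomial divided by a product of factors $1-q^i$. So $v_0(F)\ge0$.

By (K1) and (K2), the pole of $F$ at a root of unity of order $p^i$, $i\ge0$, has order
at most $Cl/p^i$. These are the only poles in the disc $v(z)>0$. Multiply $F$ by the
corresponding powers of cyclotomic polynomials and apply the maximum principle. The
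cyclotomic polynomial of order $p^i>1$ has $v_\varrho\le\min(1,p^i\varrho)$. Therefore
$$
v_\varrho(F)\ge-Cl\Bigl(\varrho+\sum_{i\ge1}\min(p^{-i},\varrho)\Bigr),
$$
which gives both estimates.
\end{proof}

\subsection{Removing the poles at $p$-th roots of unity}

Put $\rho=4/p^2$ and let $\mathbb D$ be the disc $v(z)\ge\rho$. The only roots of unity
in $\mathbb D$ are those with $q^p=1$. The function $\eta=-\log q^p$ equals $1-q^p$
times a unit of valuation zero on $\mathbb D$. Put
$$
\omega(\xi)=\frac{\prod_{k=0}^{p-1}(1-q^ke^{-\xi})}{1-e^{-p\xi}},\qquad
\vartheta=\omega(0)=\frac1p\prod_{k=1}^{p-1}(1-q^k).
$$
At a primitive $p$-th root of unity, $\omega=1$ identically in $\xi$. For $m=p$ the
function $d$ satisfies $d(\xi+\eta)=\omega(\xi)d(\xi)$.

\begin{lm}\label{lm:G}
There is a unipotent class $G(q)$, analytic on $\mathbb D\setminus\{z=0\}$, such that
$\Delta_\zeta=\vartheta^{c_1/\eta}G$ at each primitive $p$-th root $\zeta$. The
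component of $\log G$ in $H^{2i}$ is $z^{-i}$ times a function which is analytic and of
valuation $\ge0$ on $\mathbb D$.
\end{lm}
\begin{proof}
Write $\log(\omega/\vartheta)=\sum_{j\ge1}\omega_j\xi^j$. In terms of Bernoulli
polynomials put
$$
\log G=\sum_i\sum_{j\ge1}\omega_j\,\eta^j\,
\frac{B_{j+1}(\xi_i/\eta)-B_{j+1}(0)}{j+1}.
$$
The difference equation determines the expansion of $\log d$ in powers of $\eta$, up
to a term independent of $\xi$. This gives the formula for $\Delta_\zeta$.

The series $z^j\omega_j\in\Q_p[[z]]$ has coefficients of valuation at least
$-j/(p-1)-v(j!)\ge-2j/(p-1)$. In particular they are integral for $j<p-1$. For
$1\le i\le n$, the coefficient of $\xi^i$ in the sum over $j$, multiplied by $z^i$, is
$$
\frac1i\sum_{j\ge i-1}\binom j{i-1}B_{j+1-i}(0)\,(z^j\omega_j)\,(\eta/z)^{j-i}.
$$
The term $j=i-1$ is analytic and integral, because $z^j\omega_j$ vanishes at the
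primitive $p$-th roots and so is divisible by $(1-q^p)/z$ in $\Z_p[[z]]$. The terms
with $i\le j<p-1$ are integral. For $j\ge p-1$ the valuation is at least
$4(p-1)(j-n)/p^2-2j/(p-1)-1$. For large $p$ this is positive, and it tends to
infinity with $j$.
\end{proof}

Let $\varphi x=(x_i^p\,\vartheta^{-\wt x_i})$, and define
\begin{equation}\label{eq:U}
P=G\cdot p^\mu\,\Sigma(\varphi x,1-q^{p^2})\,p^{-\mu},\qquad U=P^{-1}\SK .
\end{equation}

\begin{prp}\label{pr:U}
The coefficients of $U$ are analytic on $\mathbb D$ apart from a pole at $z=0$.
\end{prp}
\begin{proof}
Only the primitive $p$-th roots $\zeta$ need to be considered. Near $\zeta$, work modulo
regular invertible factors on the right. By (K1) we may replace $\Sigma$ by $\Delta S$,
with argument $-\log q^{p^2}=p\eta$. By (\ref{eq:div}),
$$
S\bigl(\varphi Q,\tau_T(\varphi x),p\eta\bigr)
=\vartheta^{c_1/p\eta}\,S\bigl(Q^p,\tau_T(\varphi x)-c_1\log\vartheta,p\eta\bigr).
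$$
Since $\vartheta(\zeta)=1$, the second argument on the right is congruent to
$\tau_T(x^p)$ modulo $\eta$. By the first equation in (\ref{eq:div}), a change of this
argument by a multiple of $\eta$ multiplies $S$ on the right by a regular invertible
factor. Conjugation by $p^\mu$ takes $c_1$ to $pc_1$. Hence $P$ has the form which (K2)
prescribes for $\SK$.
\end{proof}

\subsection{The normalized input}

We want to pass to cohomology by taking parts of weight zero. For this $\tau_T$ must
have only terms of weight $\ge1$, and $T$ must have small denominators. Both follow
from a linear condition on a Birkhoff factor. This is the normalization by a
complementary subspace with which Barannikov defines flat coordinates
\cite[Theorem 1]{Bar}. In our case the complementary subspace is determined by $P$.

Let $\sigma$ be the coefficient of $z^{-1}$ in $U_-(1)$. A subscript $e$ denotes the part
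of degree $e$. Adding to $T$ a term $T'$ of degree $e$ does not change $P$ modulo
$\m^{e+1}$, and $U_0=G^{-1}$ is a multiplication operator. Hence it adds $\ch T'$ to
$\sigma_e$. So there is a unique $T$ with
\begin{equation}\label{eq:norm}
\tau_T-\tau_T(0)\equiv t\pmod{\m^K},\qquad \sigma_e=0\quad\text{for }e\ge K .
\end{equation}
Its terms of degree less than $K$ are rational and independent of $p$. From now on $T$ is
this series.

\begin{lm}\label{lm:wt}
All terms of $\tau_T$ have weight $\ge1$. All terms of $\Sigma$, $P$ and $U_-$ have
weight $\ge0$.
\end{lm}
\begin{proof}
Modulo any power of $\m$, the first statement implies the second. Indeed, $\Sigma$ is the
Birkhoff factor of $\Delta S$, and $U_-$ is that of $P^{-1}\Sigma$. The class $G$ has
weight $\ge0$ by Lemma \ref{lm:G}. The substitutions in (\ref{eq:U}) do not lower
weights, since $\ord_z\vartheta=p-1$.

Suppose that the first statement holds in degrees less than $e$, where $e\ge K$. Let
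$\ch T'$ be the part of weight less than $1$ in $(\tau_T)_e$. For the input $T-T'$ the
statement holds through degree $e$, so its $\sigma_e$ has weight $\ge1$. But this
$\sigma_e$ equals $-\ch T'$. Hence $T'=0$.
\end{proof}

\begin{prp}\label{pr:est}
$\Sigma$ is bounded of level $1$, and $U_-$ is bounded of level $2$.
\end{prp}
\begin{proof}
Put $\varepsilon=10C_1/p^2$, where $C_1$ is specified below. We show by induction on $e$
that every coefficient $a$ of $T_e$ satisfies
\begin{equation}\label{eq:ind}
a\in\Z_p\qquad\text{or}\qquad v(a)\ge2-\varepsilon e .
\end{equation}
For $e<K$ this holds when $p$ is large. Assume it in degrees less than $e$.

Call a factor $m_i$ in (\ref{eq:exp}) \emph{bad} if $a_i\notin\Z_p$. For such $a_i$ and
$j\ge1$ we have $v\binom{a_i}j\ge jv(a_i)-(j-1)$. Suppose that a product of terms of
(\ref{eq:exp}) contains $k\ge1$ bad factors, counted with multiplicity, of total degree
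$e'$. Then its binomial coefficients have total valuation at least
\begin{equation}\label{eq:bad}
k+1-\varepsilon e'.
\end{equation}

First factorize $\SK$ on the disc $v(z)\ge2/p$, where its only pole is $z=0$. Lemma
\ref{lm:F} and (\ref{eq:bad}) show that the coefficients of $\Sigma_i$ have valuation at
least $-Ci/p$ for $i<e$. This $C$ does not depend on $C_1$, once $p$ is so large that
$\varepsilon\le1/p$.

Next consider a term of $\Sigma_i$ which raises cohomological degree by $2d$, and which
contains $z^{-j}$ and a monomial of weight $d'$. We have $j,|d'|\le Ci$, and
$d+d'-j\ge0$ by Lemma \ref{lm:wt}. Its contribution to $G^{-1}P$ has degree $pi$ and
contains the factor $p^d\vartheta^{-d'}(1-q^{p^2})^{-j}$. Now
$$
v_\rho(\vartheta)=-1+O(1/p),\qquad v_\rho(1-q^{p^2})=1+4/p .
$$
So this contribution has $v_\rho\ge-Ci/p=-C(pi)/p^2$. Define its length to be its degree
$pi$.

Finally factorize $U$ on $\mathbb D$, which is possible by Proposition \ref{pr:U}. Each
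term of $(U_-)_e$ is obtained by products and projections from nonconstant terms of $\SK$
and $G^{-1}P$, and from $G^{\pm1}$ and its Birkhoff factors. The latter have
$v_\rho\ge-C/p^2$, and their number is at most a constant times the total length $l$ of
the former. Hence, apart from its binomial coefficients, the term has
$v_\rho\ge-C_1l/p^2$. This defines $C_1$. The same bound holds for its coefficients,
since it is a polynomial in $1/z$.

By (\ref{eq:norm}), $-\ch T_e$ is the sum of the contributions to $\sigma_e$ which do not
involve $T_e$. We check that each of them satisfies (\ref{eq:ind}). A contribution
without bad factors has valuation at least $-C_1e/p^2$. If it is not integral, then
$C_1e/p^2\ge1$, and so $-C_1e/p^2\ge2-\varepsilon e$. A contribution with $k\ge1$ bad
factors has length at most $k+e-e'$. Its valuation is therefore at least
$$
k+1-\varepsilon e'-C_1(k+e-e')/p^2 .
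$$
This is at least $2-\varepsilon e$ when $k\ge2$. It is so for $k=1$ as well, since then
$e>e'$. The induction is complete, and the estimates above now hold in all degrees.
\end{proof}

\subsection{Passage to cohomology}

\begin{proof}[Proof of Theorem \ref{th:frob}]
Let $\tau$ be the part of weight one in $\tau_T$, and let a bar denote the part of weight
zero. By (K1), $\bar\Sigma=S(Q,\tau,z)$. Hence this series and $\tau$ are bounded of
level $1$. Inverting the map $x\mapsto(Q,\tau)$ shows that $S$ is bounded of level $1$.
By (\ref{eq:div}), so is the quantum product.

The leading terms of $\vartheta$ and $1-q^{p^2}$ at $z=0$ are $w/p^2z$ and $p^2z$. The
homogeneity of $S$ therefore gives
$$
\bar P=\bar G\,(w/pz)^\mu\,S(Q^p,\tau(x^p),w)\,(w/pz)^{-\mu}.
$$
Put $W=\overline{U_-}$. The factorization of $P^{-1}\Sigma$ gives $S(Q,\tau,z)=\bar PWR$,
where $R$ is regular at $z=0$ and has weight zero. The class $\bar G$ commutes with
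$\nabla_0$, and $(w/pz)^\mu$ is horizontal from $\nabla_0^\varphi$ to $\nabla_0$. Hence
(\ref{eq:S}) gives
$$
W\circ\nabla^B_x\circ W^{-1}
=(w/pz)^\mu\circ\nabla^\varphi_{(Q^p,\tau(x^p))}\circ(w/pz)^{-\mu}.
$$
This is property 3. The right side is bounded of level $2$, because $p/w$ is integral and
the substitution of $x^p$ raises the level by one. So $B$ is bounded of level $2$.

It remains to arrange $R\equiv1$. For $p>K$ we have $R\equiv W^{-1}\bar G^{-1}S$ modulo
$\m^K$, so the truncation $R_{<K}$ is integral for large $p$. Replace $W$ by $WR_{<K}$ and
$R$ by $R_{<K}^{-1}R$.
\end{proof}

\section{Test families}\label{s:test}

From now on $L$ is a number field, and $p$ runs over the primes which split completely in
$L$. For each of them we fix an embedding $L\subset\Q_p$. The variable $c$ is auxiliary
and is not counted in degrees.

\subsection{An approximation lemma}

The next lemma is a version of Artin approximation \cite{Ar} which is uniform in $p$. The
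proof follows Artin's induction.

\begin{lm}\label{lm:artin}
Let $h$ be a finite system of elements of $L[c][[s,y]]$, where $y=(y_1,\dots,y_d)$. Let
$y^0$ be a solution of $h=0$ in $sL[c][[s]]$. After a substitution $c\mapsto s^ac$ in $h$
and $y^0$, for every $K$ there is a $K'$ with the following property.

Suppose that for each $p$ we are given a system $\tilde h$ and a substitution
$y\mapsto\psi(s,c,y)$ over $\Q_p$ such that
$$
\tilde h\equiv h,\quad\psi\equiv y\pmod{(s,y)^{K'}},\qquad(\tilde h)=(h\circ\psi),
$$
and that $\tilde h$ is bounded of level $i$. Then for large $p$ the system $\tilde h=0$
has a solution $\tilde y\equiv y^0\pmod{s^K}$ which is bounded of level $i$. If
$\tilde h=h$, the solution can be chosen over $L$, independent of $p$.
\end{lm}
\begin{proof}
Let $I=(h)$, and let $r$ be the rank of $\p h/\p y$ at $y^0$. Adjoin the minors of size
$r+1$ to $h$, and repeat until the ideal stabilizes. Adjoin the same expressions to
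$\tilde h$. The ideal generated by $I$ and the Jacobian minors of a given size is
independent of the generators and of the coordinates $y$. So the hypotheses are preserved,
with a bounded loss in $K'$.

Among the minors of size $r$ choose one, say $D=\det(\p h_j/\p y_k)_{j,k\le r}$, whose
value at $y^0$ has the least order $m$ in $c$. Localize and complete at the prime
$(y-y^0)$. There $h_1,\dots,h_r$ are part of a system of coordinates. The image of $I$
modulo them is a proper ideal which is stable under all derivatives, so it is zero. Hence
$D'I\subset(h_1,\dots,h_r)$ for some $D'$ with $D'(y^0)\ne0$. After a substitution
$c\mapsto s^ac$ we have
\begin{equation}\label{eq:minor}
D(y^0)=s^{m'}c^m(\lambda+O(s)),\qquad\lambda\in L^\times .
\end{equation}

Let $K_1$ be large. We claim that there is a bounded $\bar y\equiv y^0\pmod{s^{K_1}}$ at
which $\tilde h$ vanishes modulo $c^{2m}$ and its minors of size $r$ vanish modulo $c^m$.
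Assume this for the moment. Then $\tilde D(\bar y)$ has the form (\ref{eq:minor}), and
$\tilde h(\bar y)$ is divisible by $s^{K_1-2m'}\tilde D(\bar y)^2$. Substitute
$y=\bar y+\tilde D(\bar y)\xi$ in the first $r$ coordinates. The equations
$\tilde h_1=\dots=\tilde h_r=0$ then take the form $\xi=F_0+F_2(\xi)$. Here $F_0$ and $F_2$
are bounded, $F_0$ is divisible by $s^{K_1-2m'}$, and $F_2\in(\xi)^2$. Their solution
$\tilde y$ is bounded.

We check that $\tilde y$ solves the whole system. By Hensel's lemma over $\Q_p(c)[[s]]$,
the equations $h_j\circ\psi=0$, $j\le r$, have a solution close to $\bar y$ with the same
last $d-r$ coordinates. The function $D'\circ\psi$ does not vanish there, so this solution
annihilates $(h\circ\psi)=(\tilde h)$. By the uniqueness in Hensel's lemma it equals
$\tilde y$.

It remains to find $\bar y$. If $m=0$, take a truncation of $y^0$. This proves the lemma
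when $c$ does not occur. In general write $y=\sum_{j<2m}y_{(j)}c^j+c^{2m}y_\infty$. The
conditions on $\bar y$ form a system in the $y_{(j)}$ in which $c$ does not occur, and
$\psi$ induces a substitution in these unknowns. Apply the case already proved, and take
for $y_\infty$ a truncation of $y^0_\infty$. If $\tilde h=h$, no step depends on $p$.
\end{proof}

\subsection{Representing a specialization}

A \emph{test family} is a substitution $x=x(s,c)$ of the form
$$
Q_i=a_is^{e_i}c^{d_i}\quad(a_i\in L,\ e_i\ge1),\qquad t^a\in sL[c][[s]],
$$
for which the eigenvalues $u_j$ of $E$ lie in $sL[c][[s]]$. A \emph{test arc} is a test
family in which $c$ does not occur.

\begin{prp}\label{pr:fam}
Every point has the formal type of some test arc. For every specialization
$\gp\subsetneq\gq$ there is a test family such that $x(s,c)$ and $x(s,0)$ have the formal
types of $\gp$ and $\gq$, and the eigenvalues merge at $c=0$ in the prescribed way.
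\end{prp}
\begin{proof}
Let $A$ be the complete local domain obtained by adjoining the eigenvalues to $\Oc/\gp$,
and let $\gq'$ be the chosen prime. By Hironaka's theorem there is a resolution of
$\Spec A$ on which $\gq'$ and the nonzero $Q_i$ define a divisor with simple normal
crossings. Some component of this divisor maps onto $V(\gq')$. Choose a closed point on
it, with formal coordinates $y_1,\dots,y_d$ such that the component is $y_1=0$. The residue
field is a number field. Put $y_1=sc$ and $y_j=b_js$ for $j>1$, with general constants
$b_j$. By Lemma \ref{lm:const} the formal types are the required ones. Each nonzero $Q_i$
becomes a monomial times $1+O(s)$. By the divisor equation, the factor $1+O(s)$ can be
absorbed into $t$. For an arc, put $y_j=b_js$ for all $j$ on a resolution of $\Spec A$.
\end{proof}

We use families in two variables only when both points have exponential type. Theorem
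\ref{th:exp}, whose proof uses only arcs, shows that this always holds. Enlarge $L$ to
contain the exponents. For an arc, also extract a root of $s$ if necessary. Then the normal
form $(g,\Lambda,\Theta)$ is defined over the fraction field of $L[c][[s]]$. For a family,
let $(g^0,\Lambda^0,\Theta^0)$ be the normal form at $c=0$. Fix a large $\ell$, and
multiply $g$ and $g^0$ by scalars so that their coefficients of order less than $\ell$ lie
in $sL[c][[s]]$. The coefficients of $\Lambda$ lie there after multiplication by a power
of $s$. We make this rescaling whenever they are used as unknowns.

Let $\Bc\subset L[c][[s]]$ be the ring of series which are bounded of level $1$.

\begin{prp}\label{pr:src}
The test family can be chosen with $t^a\in\Bc$, with the finitely many coefficients just
mentioned in $\Bc$, and with all other coefficients of $g$ and $g^0$ in the fraction field
of $\Bc$.
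\end{prp}
\begin{proof}
Write $t=t_0+ct_1$. Take as unknowns $t_0$, $t_1$ and these finitely many coefficients.
Impose all polynomial relations over $L[s]$ which hold among the entries of $E(Q,t)$ and
the coefficients of $g$ and $\Lambda$. Do the same for $E(Q|_{c=0},t_0)$, $g^0$ and
$\Lambda^0$. This system is bounded of level $1$ by Theorem \ref{th:frob}. Apply Lemma
\ref{lm:artin} with $\tilde h=h$, and put $c=0$ in the resulting $g^0,\Lambda^0$.
Polynomial expressions which were zero remain zero. For large $K$, any finite set of
nonzero ones remains nonzero. By (F1) the formal types are unchanged.
\end{proof}

We fix such a family. It does not depend on $p$. We now find a family of the same kind for
the connection $\nabla^B$.

\begin{prp}\label{pr:tgt}
After a further substitution $c\mapsto s^ac$, the following holds for every large $K$, if
Theorem \ref{th:frob} is applied with a sufficiently large integer in place of $K$. For
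large $p$ there is a family $\tilde x=(Q,\tilde t)$ such that $\nabla^B_{\tilde x}$ has a
normal form $(\tilde g,\tilde\Lambda,\Theta)$, and at $c=0$ a normal form
$(\tilde g^0,\tilde\Lambda^0,\Theta^0)$. The series $\tilde t$, $\tilde\Lambda$,
$\tilde\Lambda^0$ are bounded of level $2$ and congruent to $t$, $\Lambda$, $\Lambda^0$
modulo $s^K$. The shapes are unchanged, and the orders of $\det\tilde g$ and
$\det\tilde g^0$ are bounded independently of $p$.
\end{prp}
\begin{proof}
Use the same unknowns. Impose the linear equations which express the shapes, and the two
equations (\ref{eq:nf}) multiplied by $z$, modulo $z^\ell$. This is the system $h$.
Replacing $\nabla$ by $\nabla^B$ gives a system $\tilde h$, which is bounded of level $2$.
Let $\psi$ be the substitution
$$
t\mapsto\tau(Q,t),\qquad g\mapsto R(Q,t)^{-1}g\bmod z^\ell,
$$
together with the same formulas for $t_0$ and $g^0$ at $Q|_{c=0}$. This determines a
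substitution in $t_1=(t-t_0)/c$. By the definition of $\nabla^B$ we have
$(\tilde h)=(h\circ\psi)$. Now apply Lemma \ref{lm:artin} and (F1).
\end{proof}

\section{Continuation of the intertwiner to $z=0$}\label{s:cont}

\subsection{The $p$-adic parameters}

We choose a small $\theta>0$, then a large $K\ge3/\theta$, and then a large $p$. In an
expression $C\theta$ the constant $C$ depends only on the test family. Let $F_0$ be a
complete valued field containing $\Q_p(s)$, with the Gauss valuation $v(s)=\theta/p$. Let
$F_0\langle c\rangle$ be the ring of analytic functions on the disc $v(c)\ge0$, and let $F$
be its completed fraction field. Setting $c=0$ does not decrease valuations in
$F_0\langle c\rangle$.

For $f$ in the fraction field of $\Bc$ put $f'=f(s^p,c^p)\in F$. For each fixed $f\ne0$ and
large $p$,
\begin{equation}\label{eq:val1}
v(f')=\theta\ord_sf .
\end{equation}
Suppose that $f\in\Bc$, and that $\tilde f\equiv f\pmod{s^K}$ is bounded of level $2$. Then
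\begin{equation}\label{eq:val2}
v(\tilde f^p-f')\ge1,\qquad\text{and}\qquad
v(\tilde f)=\tfrac\theta p\ord_sf\quad\text{if }\ord_sf<K .
\end{equation}
Indeed, the common truncation has coefficients in $\Z_p$, and the remainders of $\tilde f$
and $f'$ have valuations at least $2/p$ and $2$.

We call $\nabla_{x'}$, in the variable $w$, the \emph{source}, and $\nabla^B_{\tilde x}$ the
\emph{target}. Let $\Ann$ be the annulus
$$
-2p^{-3/2}<v(z)<-p^{-3/2}.
$$
On $\Ann$ we have $1-2p^{-1/2}<v(w)<1-p^{-1/2}$. By homogeneity, the terms of degree $e$ in
$B$ and $W^{\pm1}$ contain only powers $z^j$ with $|j|\le C(e+1)$. Hence $B(\tilde x,z)$
converges on the disc $v(z)>-2p^{-3/2}$, and $W(\tilde x,z)^{\pm1}$ converges on $\Ann$.

\begin{lm}\label{lm:g}
Let $\sum f_kw^{k/b}$ be an entry of $g^{\pm1}$ or $(g^0)^{\pm1}$. For large $p$ one has
$v(f_k')\ge-C\theta(|k|+1)$ for all $k$. In particular, the normal form of the source
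converges for $v(w)\ge\frac12$.
\end{lm}
\begin{proof}
By (\ref{eq:nf}) the entry satisfies a scalar differential equation with coefficients in
$\Bc[w^{1/b}]$. Its indicial roots are algebraic, by Lemma \ref{lm:const}. So there is a
recurrence
$$
d\,P_0(k)f_k=\sum_{i=1}^{i_0}P_i(k)f_{k-i},
$$
with $0\ne d\in\Bc$ and $P_i\in\Bc[k]$, where $P_0$ is monic with roots in $L$. For such a
root $\nu$ and a positive integer $j\ne\nu$, taking the norm gives
$v(j-\nu)\le C\log(j+1)/\log p$. Consequently
$$
\sum_{j\le k,\ j\ne\nu}v(j-\nu)\le\frac k{p-1}+\frac{C\log(k+1)}{\log p}\le\theta k
$$
for large $p$. The estimate follows from this and (\ref{eq:val1}).
\end{proof}

\begin{prp}\label{pr:Phi}
On $\Ann$ there is a horizontal isomorphism $\Phi$ from $\nabla^\varphi_{x'}$ to the target.
The coefficients of $\Phi^{\pm1}$ lie in $F_0\langle c\rangle$, and
$v(\Phi^{\pm1})\ge-\theta$. The functions
$$
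\Dw_j=\exp(\tilde u_j/z-u_j'/w)
$$
are units of valuation zero on $\Ann$, with coefficients in $F_0\langle c\rangle$.
\end{prp}
\begin{proof}
Theorem \ref{th:frob} gives such an isomorphism, of valuation $-O(p^{-1/2})$, with the point
$(Q^p,\tau(\tilde x^p))$ in place of $x'$. By the divisor equation this point has the same
connection as $(Q',t'')$, where
$$
t''=\tau(\tilde x^p)+\sum_{a_i\ne0}\log(a_i^{p-1})D_i .
$$
By (\ref{eq:val2}) and Theorem \ref{th:frob}, $v(t''-t')\ge1$. Consider the Taylor series
for parallel transport from $t'$ to $t''$ with respect to $\p_{t^a}+w^{-1}\phi_a\star$. Its
terms of order $k$ have valuation at least $k(1-v(w)-\frac1{p-1})$. So it converges on
$\Ann$ to an invertible matrix congruent to $1$. The composition of the two maps is $\Phi$.

By Wilson's theorem and (\ref{eq:val2}),
$$
\Dw_j=\exp(Z+Z^p/p)\exp(az^{-p}),\qquad Z=\tilde u_j/z,\quad v(a)\ge0 .
$$
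The second factor converges since $v(z^{-p})>p^{-1/2}$. The first is Dwork's splitting
function. It equals the Artin--Hasse exponential times
$\exp(-\sum_{i\ge2}Z^{p^i}/p^i)$, and it converges since $v(Z)>p^{-3/2}$. Both factors are
congruent to $1$.
\end{proof}

\subsection{Comparison of radii}

\begin{thm}\label{th:exp}
At every point the quantum connection has exponential type and rational exponents. For a test
family as above, the matrix
$$
M(z)=\Phi(z)\,g'(w)\,\diag(\Dw_j)
$$
extends from $\Ann$ to the disc $v(z)>-2p^{-3/2}$, with at most a pole at $z=0$, and so does
its inverse. The $j$-th column of $M$ has order at least $-p\nu_j-C$ at $z=0$. The $j$-th row
of $M^{-1}$ has order at least $p\nu_j-C$. The same holds for the matrix $M^0$ formed at
$c=0$ from $g^0$.
\end{thm}
\begin{proof}
Start with a test arc, whose formal type may be arbitrary. Fix $j$. Add $\tilde u_j/z$ to
the target connection and $u_j'/w$ to the source connection. Then $\Phi\,\Dw_j$ identifies
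the twisted target on $\Ann$ with the pull-back of the twisted source.

For each $i$ with $\Lambda_i\ne u_j/z$, let $a_iz^{-\kappa_i}$ be the leading term of
$\Lambda_i-u_j/z$, and put $m_i=\ord_sa_i$. Here $0<\kappa_i\le1$, and $m_i>0$ if
$\kappa_i=1$. By (P5), (P1) and (\ref{eq:val2}), for large $\varrho$ the nonzero numbers
$f(\varrho)$ of the twisted target are
\begin{equation}\label{eq:near0}
\kappa_i\varrho+\frac1{p-1}-\frac{\theta m_i}p .
\end{equation}
If $\theta$ is small, then by Lemma \ref{lm:g}, (P1) and (\ref{eq:val1}), those of the
twisted source over the image of $\Ann$ are $\kappa_iv(w)+\frac1{p-1}-\theta m_i$. They are
less than $\frac p{p-1}$, and $v(w)=1+p\varrho$. By (P2), the nonzero numbers $f(\varrho)$
of the twisted target on $\Ann$ are therefore
\begin{equation}\label{eq:onA}
\kappa_i\varrho+\frac1{p-1}-\frac{\theta m_i}p-\frac{1-\kappa_i}p .
\end{equation}
The sum of all the $f(\varrho)$ is convex, and it has the same slope at both ends of the
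punctured disc. So it is affine. Comparing (\ref{eq:near0}) with (\ref{eq:onA}) gives
$\sum(1-\kappa_i)=0$. Thus all $\kappa_i=1$, and in particular $\Lambda_j=u_j/z$. By
Proposition \ref{pr:fam}, this proves exponential type at every point.

We may now take $b=1$, and repeat the computation for an arc or a family. Let $m$ be the
multiplicity of $u_j$. The convex function $f_1+\dots+f_{N-m}$ agrees with the affine function
$f_1+\dots+f_N$ near both ends, and hence everywhere. So the last $m$ functions vanish. If
$m<N$, the function $f_{N-m}$ is concave and positive near both ends, so it is positive
everywhere. By (P3), the twisted target has a direct summand of rank $m$ on the punctured
disc, on which all $f$ vanish.

On $\Ann$ the columns of $M$ with $u_i=u_j$ identify this summand with $z\p_z-p\Theta_u$,
where $\Theta_u$ is the corresponding block of $\Theta$. By (P4) this identification extends
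to the punctured disc. Near $z=0$ the columns of $\tilde g$ identify the same summand with
$z\p_z-\Theta_u$. Doing this for all $j$ and using (\ref{eq:mono}), we obtain
$M=\tilde g\,\Gamma$ near $z=0$, where $\Gamma$ is invertible and
$$
\Gamma_{ij}=\mathrm{const}\cdot z^{\nu_i-p\nu_j},\qquad
(\Gamma^{-1})_{ji}=\mathrm{const}\cdot z^{p\nu_j-\nu_i}.
$$
This gives the bounds on the orders. The function $\det M$ satisfies a first order linear
equation without singularities on the punctured disc, so it has no zeros there. Finally,
multiplication by $p$ permutes the classes of the $\nu_j$ modulo $\Z$, so the $\nu_j$ are
rational. The proof at $c=0$ is the same, over $F_0$.
\end{proof}

\section{Semicontinuity}\label{s:semi}

By Theorem \ref{th:exp}, the spectrum of every block is defined at every point. Let
$\delta(\gp)$ be the largest spectral dimension of a block at $\gp$. The problem described in
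the introduction is the following.

\medskip
\noindent\textbf{Semicontinuity conjecture.} \emph{The function $\delta$ is upper
semicontinuous on $\Spec\Oc$. In particular $\delta\le\dim X$ everywhere.}
\medskip

We prove it for each block separately, and for the whole spectrum.

\subsection{The main theorem}

\begin{thm}\label{th:main}
Let $X$ be a smooth complex projective variety and let $\gp\subset\gq$ be a specialization.
Let $u$ be an eigenvalue at $\gq$, with spectrum $\alpha_1\le\dots\le\alpha_m$. Let
$\beta_1\le\dots\le\beta_m$ be the union of the spectra of the eigenvalues at $\gp$ which
specialize to $u$. Then
$$
\beta_1+\dots+\beta_k\ \ge\ \alpha_1+\dots+\alpha_k\qquad(1\le k\le m),
$$
and both sides vanish for $k=m$.
\end{thm}
\begin{proof}
The sum of the spectrum of a block is minus the trace of $\Pi_u(0)\mu$. It vanishes because
$E$ is self-adjoint and $\mu$ is skew-adjoint for the Poincar\'e pairing.

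Fix $k$, and put $\alpha=\alpha_1+\dots+\alpha_k$ and $\beta=\beta_1+\dots+\beta_k$. Suppose
that $\beta<\alpha$. Then $\gp\ne\gq$. Represent the specialization by a test family as in
section \ref{s:test}, and use the notation of section \ref{s:cont}. Valuations of functions
of $z$ are taken on one fixed circle in $\Ann$.

\smallskip
\emph{A vector from the general fibre.} By (\ref{eq:spec}) there is a set $J$ of $k$ indices,
with $u_j|_{c=0}=u$ for $j\in J$, such that
$$
g_J=z^a(c^dy+O(z)),\qquad a+\nu_J=\beta .
$$
Here $y\in\wedge^kH\otimes\Bc$, and $d$ is chosen so that $y_0=y|_{c=0}\ne0$. By (F2), $y$
lies in the $k$-th exterior power of the sum of the generalized eigenspaces with
$u_j|_{c=0}=u$. The spectral projector onto this sum is regular at $c=0$. Let $\Pi$ be the
projector (F2) of the block $u$ at $c=0$. It follows that
\begin{equation}\label{eq:y0}
\wedge^k\Pi(0)\,y_0=y_0 .
\end{equation}
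Put
$$
Y=(\wedge^k\Phi)\,y'\prod_{j\in J}\Dw_j=\sum_{i\in\Z}Y_iz^i .
$$
The $Y_i$ have entries in $F_0\langle c\rangle$. By Lemma \ref{lm:g} and Proposition
\ref{pr:Phi}, the difference $Y-c^{-pd}w^{-a}M_J$ has valuation at least $1-C\theta$. By
Theorem \ref{th:exp}, $w^{-a}M_J$ has order at least $-p\beta-C$ at $z=0$. Hence
\begin{equation}\label{eq:small}
v(Y_iz^i)\ge1-C\theta\qquad\text{for }i<-p\beta-C .
\end{equation}
This inequality remains true after setting $c=0$.

\smallskip
\emph{A covector from the special fibre.} Now set $c=0$. The $\tilde u_j$ with $j\in J$ become
eigenvalues of the target which are congruent to $u$ modulo $s^K$. By Proposition
\ref{pr:tgt} there is only one such eigenvalue. So the functions $\Dw_j$, $j\in J$, all
become the function $\Dw$ of the block $u$. Choose a coordinate function $\lambda$ on
$\wedge^kH$ with $\lambda(y_0)\ne0$, and put
$$
Y^*=\lambda\circ\wedge^k\Pi'(w)\circ\wedge^k\Phi^{-1}\cdot\Dw^{-k}.
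$$
Since $\Pi$ is a power series, Lemma \ref{lm:g} gives $v(Y^*)\ge-C\theta$. Expanding $\Pi$ in
terms of $g^0$ gives
$$
Y^*=\sum_I\lambda\bigl((g^0_I)'(w)\bigr)\cdot\bigl(\text{row $I$ of }\wedge^k(M^0)^{-1}\bigr),
$$
where $I$ runs over the $k$-element subsets of the block $u$. By (\ref{eq:spec}) the first
factor has order at least $p(\alpha-\nu^0_I)$ in $z$. By Theorem \ref{th:exp} the second has
order at least $p\nu^0_I-C$. Thus $Y^*$ contains only powers $z^i$ with $i\ge p\alpha-C$.

\smallskip
\emph{The pairing.} At $c=0$ we have $Y^*(Y)=\lambda(\wedge^k\Pi'(w)\,y_0')$. By
(\ref{eq:y0}) the constant term of this series is $\lambda(y_0)'$. By (\ref{eq:val1}) its
valuation is at most $C\theta$.

The constant term also equals $\sum_iY^*_{-i}(Y_i)$, where only $i\le-p\alpha+C$ occur. Since
$\beta<\alpha$, all these $i$ lie in the range of (\ref{eq:small}) when $p$ is large. So the
constant term has valuation at least $1-C\theta$. For small $\theta$ this is a contradiction.
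\end{proof}

\subsection{Consequences}

\begin{cor}
The function $\delta$ is upper semicontinuous in the Zariski topology of $\Spec\Oc$.
\end{cor}
\begin{proof}
It is constructible by Lemma \ref{lm:const}. By the case $k=1$ of Theorem \ref{th:main} it
does not decrease under specialization.
\end{proof}

\begin{cor}\label{cor:dim}
At every point, let $\beta_1,\dots,\beta_N$ be the union of the spectra of all blocks. Then for
every convex function $f$ on $\mathbb R$,
$$
\sum_if(\beta_i)\ \le\ \sum_k\dim H^k(X)\,f\Bigl(\frac{k-n}2\Bigr).
$$
In particular all spectral numbers lie in $[-n/2,n/2]$, and $\delta\le n$.
\end{cor}
\begin{proof}
Every point specializes to $\m$. There the connection has a single block, with fundamental
solution $z^{-\mu}z^{c_1}$. Its spectrum consists of the eigenvalues of $-\mu$, which are
those of $\mu$. Apply Theorem \ref{th:main} and the Hardy--Littlewood--P\'olya inequality for
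majorization.
\end{proof}

\begin{rem}
Flatness and the pairing alone do not imply these statements. Take
$\mu=\diag(-\frac32,-\frac12,\frac12,\frac32)$ and
$$
E=2\begin{pmatrix}0&aQ&0&a^2Q^2\\1&0&bQ&0\\0&1&0&aQ\\0&0&1&0\end{pmatrix}.
$$
This is a flat homogeneous family with a pairing. At $z=1$ its scalar operator is
$D^4-Q((2a+b)D(D+1)+a)$, where $D=Q\p_Q$. For $Q\ne0$ the block $u=0$ has spectral dimension
$1+2\sqrt{(b-2a)/(b+2a)}$. The cubic threefold has $(a,b)=(6,15)$, which gives $5/3$. The
choice $(a,b)=(-7,50)$ gives $11/3$, which exceeds the value $3$ at $Q=0$.
\end{rem}

\begin{cor}
Let $X$ be a Fano manifold. The inequalities of Corollary \ref{cor:dim} hold for the small
quantum connection at every nonzero complex value of the Novikov variables. The largest spectral
dimension at such a value is an upper bound for $\delta$ at the generic point of any linear
subspace of the $t$-variables, with generic $Q$. This includes the subspace of Hodge classes,
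on which the Hodge atoms are defined.
\end{cor}
\begin{proof}
Choose the $D_i$ so that a positive multiple of $c_1$ equals $\sum e_iD_i$ with integers
$e_i>0$. By homogeneity, the connection at $Q_i=q_is^{e_i}$, $t=0$, differs from the small
quantum connection at $(q_i)$ only by a rescaling of $z$ and a gauge transformation independent
of $z$. This substitution defines a point of $\Spec\Oc$, to which the generic points in
question specialize.
\end{proof}

\end{document}
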